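\documentclass{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\fin}{\mathrm{Fin}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}

\begin{document}

\title[Extendability to $F_\sigma$ ideals]{Extendability to $F_\sigma$ ideals: a local dichotomy and the optimal counterexample}
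\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A. Kwela found a $\bS^0_6$ ideal which is neither extendable to an $F_\sigma$ ideal nor Kat\v{e}tov above $\conv$. We determine the least complexity of such an ideal: it can be the intersection of a $\bS^0_4$ set and a $\bP^0_4$ set, but it cannot be $\bS^0_4$ or $\bP^0_4$. We also prove that every analytic ideal is extendable to an $F_\sigma$ ideal or has a restriction Kat\v{e}tov above $\conv$, which answers a question of D. Meza-Alc\'antara. It follows that there is no tall analytic Ramsey ideal.
\end{abstract}

\maketitle

\section{Introduction}

An ideal on an infinite countable set $X$ is a family $\I\subseteq\cP(X)$ which is hereditary (i.e., closed under subsets), is closed under finite unions, contains all finite subsets of $X$ and does not contain $X$. Unless stated otherwise, $X=\omega$. The restrictions of $\I$ are the ideals $\I|A=\I\cap\cP(A)$, where $A\notin\I$. Topological notions refer to the product topology on $\cP(X)=2^X$. We call an ideal \emph{extendable} if it is contained in an $F_\sigma$ ideal.

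The problem of recognizing extendable ideals involves the following notions:
\begin{itemize}
\item $\J$ is Kat\v{e}tov above $\I$, written $\I\leq_K\J$, if some $f:\bigcup\J\to\bigcup\I$ satisfies $f^{-1}[A]\in\J$ for all $A\in\I$;
\item $\conv$ consists of those subsets of $\mathbb{Q}\cap[0,1]$ which have finitely many accumulation points in $[0,1]$;
\item $\fin\otimes\fin$ consists of those subsets of $\omega\times\omega$ which have finitely many infinite vertical sections.
\end{itemize}
An ideal Kat\v{e}tov above $\conv$ is never extendable. M. Hru\v{s}\'ak (\cite[Question 5.16]{Hrusak}, \cite[Question 5.8]{Hrusak2}) asked about the converse, and D. Meza-Alc\'antara (\cite[Question 4.4.6]{Meza}) about its local form.

\begin{question}\label{qH}
Does every non-extendable Borel ideal $\I$ satisfy $\conv\leq_K\I$?
\end{question}

\begin{question}\label{qM}
Does every non-extendable Borel ideal $\I$ satisfy $\conv\leq_K\I|A$ for some $A\notin\I$?
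\end{question}

The answer to Question \ref{qH} is positive for analytic P-ideals (\cite[Theorem 4.2]{Gdansk}), and the answer to Question \ref{qM} is positive when the forcing $\cP(\omega)/\I$ is proper (\cite[Theorem 3.2.14]{Meza}). In \cite{Kwela}, A. Kwela gave a $\bS^0_6$ counterexample to Question \ref{qH}. He left open both Question \ref{qM} and the case of $\bS^0_4$ ideals in Question \ref{qH}.

These problems turn out to be connected with a third one. An ideal $\I$ is \emph{tall} if every infinite set has an infinite subset in $\I$. It is \emph{Ramsey} if for every $A\notin\I$ each coloring $c:[A]^2\to2$ has a homogeneous set not belonging to $\I$. M. Hru\v{s}\'ak, D. Meza-Alc\'antara, E. Th\"ummel and C. Uzc\'ategui showed in \cite{HMTU} that a tall Ramsey ideal can be coanalytic but cannot be $F_\sigma$, and they posed the following.

\begin{question}\label{qR}
Is there a tall Borel Ramsey ideal?
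\end{question}

Recent partial results on Question \ref{qR} can be found in \cite{CDU} and \cite{Pelayo}. In this paper we prove the following, in ZFC.
\begin{itemize}
\item Question \ref{qH} has a positive answer for all $\bS^0_4$ ideals and all $\bP^0_4$ ideals, whereas Kwela's ideal is the intersection of a $\bS^0_4$ set and a $\bP^0_4$ set. It has the least Wadge degree among all Borel counterexamples (Theorem \ref{optimal}).
\item Question \ref{qM} has a positive answer, even for analytic ideals (Theorem \ref{local}).
\item Question \ref{qR} has a negative answer, even for analytic ideals (Theorem \ref{ramsey}).
\end{itemize}

Section 2 collects the tools. Question \ref{qM} is settled in Section 3, the optimal complexity in Section 4, and Question \ref{qR} in Section 5. In Section 6 we discuss the sharpness of the local result.

\section{Preliminaries}

We identify $n\in\omega$ with $\{0,\ldots,n-1\}$ and write $A\subseteq^*B$ if $A\setminus B$ is finite. A pseudo-intersection of a family of sets is any set $B$ such that $B\subseteq^*X$ for all members $X$ of that family. A set $X$ splits $B$ if both $B\cap X$ and $B\setminus X$ are infinite. We will use three known facts.

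\begin{proposition}\label{known}
Let $\I$ be an ideal.
\begin{itemize}
\item[(a)] $\conv\leq_K\I$ if and only if there is a countable family $\cA$ such that every $B\notin\I$ is split by a member of $\cA$ (\cite[Theorem 2.4.3]{Meza}).
\item[(b)] If $\I$ is $F_\sigma$, then every decreasing sequence of sets outside $\I$ has a pseudo-intersection outside $\I$ (\cite{Just}).
\item[(c)] If $\I$ is extendable, then $\conv\not\leq_K\I$ (\cite[Propositions 3.4 and 4.1]{Gdansk} and \cite[Subsection 2.7]{Meza}).
\end{itemize}
\end{proposition}

Applying (a) to the family of columns of $\omega\times\omega$, one gets the well-known relation $\conv\leq_K\fin\otimes\fin$.

Membership in an ideal will be verified by means of a game.

\begin{definition}
Let $\I$ be an ideal and $B\subseteq\omega$. In round $n\in\omega$ of the game $G(\I,B)$, Player I plays $l_n\in\omega$ and Player II answers with a finite, possibly empty, set $E_n\subseteq B\setminus l_n$. Player I wins if $\bigcup_nE_n\in\I$.
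\end{definition}

The next lemma is the usual interleaving of two plays, familiar from filter games (cf. \cite{LL}).

\begin{lemma}\label{game}
If Player I has a winning strategy in $G(\I,B)$, then $B\in\I$.
\end{lemma}

\begin{proof}
Let $n_0$ be the first move of the strategy and let $n_1=n_0+1$. We run two plays against the strategy, an even one and an odd one. Given $n_j<n_{j+1}$, let Player II play $B\cap[n_j,n_{j+1})$ in the play having the parity of $j$, and choose $n_{j+2}>n_{j+1}$ not smaller than the reply of Player I. All these moves are legal. The outcomes of both plays belong to $\I$, and their union is $B\setminus n_0$.
\end{proof}

Analyticity will be used through the following standard representation.

\begin{lemma}\label{scheme}
For every analytic ideal $\I$ there are hereditary families $\I_s$, $s\in\omega^{<\omega}$, such that:
\begin{itemize}
\item[(a)] $\I_\emptyset=\I$ and $\I_s=\bigcup_k\I_{s^\frown k}$ for all $s$;
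\item[(b)] if $\alpha\in\omega^\omega$ and $F_0\subseteq F_1\subseteq\ldots$ satisfy $F_n\in\I_{\alpha|n}$ for all $n$, then $\bigcup_nF_n\in\I$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a continuous surjection $\pi:\omega^\omega\to\I$. Let $\I_s$ consist of all subsets of the sets $\pi(\beta)$, where $\beta(i)\leq s(i)$ for all $i<|s|$. Item (a) is clear. In (b), choose $\beta_n$ witnessing $F_n\in\I_{\alpha|n}$. Since $\beta_n(i)\leq\alpha(i)$ for $n>i$, a subsequence of $(\beta_n)$ converges to some $\beta\in\omega^\omega$. By continuity, $\bigcup_nF_n\subseteq\pi(\beta)$.
\end{proof}

\section{The local dichotomy}

We first describe what non-extendability means at a single ultrafilter. The proof is an unfolded form of known game arguments for $F_\sigma$ separation (cf. \cite{DSR}, \cite{LR} and \cite[Theorem 3.2.7]{Meza}).

\begin{lemma}\label{ultra}
Let $\I$ be a non-extendable analytic ideal. Then every free ultrafilter $\U$ contains sets $\omega=X_0\supseteq X_1\supseteq\ldots$ all of whose pseudo-intersections belong to $\I$.
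\end{lemma}

\begin{proof}
Call a subset of $\cP(\omega)$ \emph{small} if it is covered by countably many closed hereditary families disjoint from $\U$. The ideal $\I$ is not small. Indeed, otherwise the finite unions of sets from the covering families would form an $F_\sigma$ ideal containing $\I$ (the set $\omega$ is not such a union, as $\U$ is an ultrafilter).

Let $(\I_s)$ be as in Lemma \ref{scheme}. For $s\in\omega^{<\omega}$ and finite $F\subseteq\omega$ put
$$\I_{s,F}=\{A\subseteq\omega:\ A\cup F\in\I_s\},$$
and call the pair $(s,F)$ \emph{large} if $\I_{s,F}$ is not small. Then $(\emptyset,\emptyset)$ is large. If $(s,F)$ is large, then $\I_{s,F}\neq\emptyset$, so $F\in\I_s$.

Fix a large pair $(s,F)$. By Lemma \ref{scheme}(a), there is $k=k(s,F)$ such that $(s^\frown k,F)$ is large. The family
$$H=\{X\subseteq\omega:\ (s^\frown k,F\cup E)\text{ is large for every finite }E\subseteq X\}$$
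is closed and hereditary. If $A\in\I_{s^\frown k,F}\setminus H$, then there is a finite $E\subseteq A$ such that $\I_{s^\frown k,F\cup E}$ is small, and $A$ belongs to this small family. Hence $\I_{s^\frown k,F}\setminus H$ is small. It follows that $H$ is not small, so we can pick $X(s,F)\in H\cap\U$.

There are only countably many sets $X(s,F)$, so it suffices to show that each pseudo-intersection $B$ of these sets is in $\I$. We describe a strategy for Player I in $G(\I,B)$. Before round $n$ he holds a large pair $(s_n,F_n)$, starting with $(\emptyset,\emptyset)$. He plays $l_n$ such that $B\setminus l_n\subseteq X(s_n,F_n)$. After the answer $E_n$ he passes to the large pair
$$(s_{n+1},F_{n+1})=(s_n{}^\frown k(s_n,F_n),\,F_n\cup E_n).$$
By Lemma \ref{scheme}(b), $\bigcup_nE_n=\bigcup_nF_n\in\I$. Thus $B\in\I$ by Lemma \ref{game}.
\end{proof}

The sequence in Lemma \ref{ultra} depends on the ultrafilter, while Proposition \ref{known}(a) requires a single countable family. The key point is that only $\fin\otimes\fin$ can prevent us from finding one.

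\begin{lemma}\label{key}
Let $\I$ be a non-extendable analytic ideal such that $\fin\otimes\fin\not\leq_K\I|A$ for all $A\notin\I$. Then $\conv\leq_K\I$.
\end{lemma}

\begin{proof}
Let $(\I_s)$ be as in Lemma \ref{scheme}. For $s\in\omega^{<\omega}$, finite $F\subseteq\omega$ and $Y\subseteq\omega$, call the triple $(s,F,Y)$ \emph{good} if
$$F\cup A\in\I_s\quad\text{for every }A\in\I\text{ with }A\subseteq Y.$$
The triple $(\emptyset,\emptyset,\omega)$ is good. If $(s,F,Y)$ is good, then $F\in\I_s$, and $(s,F\cup E,Y)$ is good for every finite $E\subseteq Y$.

\smallskip
\noindent\emph{Claim.} If $(s,F,Y)$ is good, then there are finitely many sets $Z_i\subseteq Y$ and numbers $k_i$ such that $Y\subseteq^*\bigcup_iZ_i$ and each $(s^\frown k_i,F,Z_i)$ is good.
\smallskip

Suppose not. Then there is a free ultrafilter $\U$ which contains $Y$, but contains no $Z\subseteq Y$ such that $(s^\frown k,F,Z)$ is good for some $k$. Let $(X_k)$ be given for $\U$ by Lemma \ref{ultra}. For each $k$ the triple $(s^\frown k,F,X_k\cap Y)$ is not good, so there is $A_k\in\I$ with
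$$A_k\subseteq X_k\cap Y\quad\text{and}\quad F\cup A_k\notin\I_{s^\frown k}.$$
Put $A=\bigcup_kA_k\subseteq Y$. The families $\I_{s^\frown k}$ are hereditary, so $F\cup A\notin\bigcup_k\I_{s^\frown k}=\I_s$. As $(s,F,Y)$ is good, this gives $A\notin\I$.

Define an injection $f:A\to\omega\times\omega$ by $f(a)=(\min\{k:\ a\in A_k\},a)$. The preimage of the $k$th column is contained in $A_k$, so it belongs to $\I$. If $C\subseteq\omega\times\omega$ has all vertical sections finite, then for every $k$ the set
$$f^{-1}[C]\setminus X_k\subseteq f^{-1}[C\cap(k\times\omega)]$$
is finite, so $f^{-1}[C]\in\I$ by the choice of $(X_k)$. Hence $\fin\otimes\fin\leq_K\I|A$. This contradiction proves the Claim.

Fix witnesses of the Claim for every good triple. Since there are countably many pairs $(s,F)$, there is a countable family $\cA$ containing $\omega$ and containing the sets $Z_i$ fixed for each good triple $(s,F,Y)$ with $Y\in\cA$. By Proposition \ref{known}(a), it remains to show that every infinite set $B$ which is not split by any member of $\cA$ belongs to $\I$.

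We describe a strategy for Player I in $G(\I,B)$. Before round $n$ he holds a good triple $(s_n,F_n,Y_n)$ with $Y_n\in\cA$ and $B\subseteq^*Y_n$, starting with $(\emptyset,\emptyset,\omega)$. One of the sets $Z_i$ fixed for this triple has infinite intersection with $B$. Since $Z_i\in\cA$, we have $B\subseteq^*Z_i$. Player I plays $l_n$ such that $B\setminus l_n\subseteq Z_i$. The answer $E_n$ is a finite subset of $Z_i$, so the triple
$$(s_{n+1},F_{n+1},Y_{n+1})=(s_n{}^\frown k_i,\,F_n\cup E_n,\,Z_i)$$
is good. As $F_n\in\I_{s_n}$ for all $n$, Lemma \ref{scheme}(b) shows that this strategy is winning. By Lemma \ref{game}, $B\in\I$.
\end{proof}

We can now answer Question \ref{qM}.

\begin{theorem}\label{local}
Every analytic ideal $\I$ satisfies at least one of the following:
\begin{itemize}
\item[(a)] $\I$ is extendable to an $F_\sigma$ ideal;
\item[(b)] $\conv\leq_K\I$;
\item[(c)] $\fin\otimes\fin\leq_K\I|A$ for some $A\notin\I$.
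\end{itemize}
In particular, if $\I$ is not extendable, then $\conv\leq_K\I|A$ for some $A\notin\I$.
\end{theorem}

\begin{proof}
The first part is Lemma \ref{key}. The second follows from $\conv\leq_K\fin\otimes\fin$.
\end{proof}

\begin{corollary}\label{char}
For an analytic ideal $\I$ the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\conv\not\leq_K\I|A$ for all $A\notin\I$;
\item[(b)] $\I|A$ is extendable for all $A\notin\I$;
\item[(c)] $\I$ is the intersection of a family of $F_\sigma$ ideals.
\end{itemize}
\end{corollary}

\begin{proof}
(a)$\implies$(b): Apply Theorem \ref{local} to $\I|A$.

(b)$\implies$(c): Given $A\notin\I$, let $\J$ be an $F_\sigma$ ideal on $A$ containing $\I|A$. Then $\{B\subseteq\omega:\ B\cap A\in\J\}$ is an $F_\sigma$ ideal which contains $\I$ and omits $A$.

(c)$\implies$(a): Given $A\notin\I$, take an $F_\sigma$ ideal $\J\supseteq\I$ with $A\notin\J$. Then $\I|A\subseteq\J|A$, so Proposition \ref{known}(c) applies.
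\end{proof}

\section{The optimal counterexample}

We begin with the two lower bounds. The first lemma follows from the work of G. Debs and J. Saint Raymond on $\bP^0_4$ filters (\cite{DSR}). We include a direct proof.

\begin{lemma}\label{pi4}
If $\I$ is a $\bP^0_4$ ideal, then $\fin\otimes\fin\not\leq_K\I|A$ for all $A\notin\I$.
\end{lemma}

\begin{proof}
Suppose that $f:A\to\omega\times\omega$ witnesses $\fin\otimes\fin\leq_K\I|A$, and put $D_i=f^{-1}[i\times\omega]$. Then $\I$ contains every $Z\subseteq A$ such that $Z\cap(D_{i+1}\setminus D_i)$ is finite for almost all $i$. Write $\I=\bigcap_n\bigcup_mG_{n,m}$, where each $G_{n,m}$ is $G_\delta$.

A \emph{box} is a pair $(i,S)$ with $S\subseteq D_i$. We also view it as the compact set $\{Z\subseteq A:\ Z\cap D_i=S\}$. Its \emph{finite extensions} are the boxes $(j,S\cup E)$, where $j\geq i$ and $E\subseteq D_j\setminus D_i$ is finite. Every nonempty relatively open subset of $(i,S)$ contains a finite extension with $j>i$. Say that a $G_\delta$ set is \emph{full} at a box if it is relatively dense in each finite extension of that box. Fullness passes to finite extensions. We need two observations.

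(i) \emph{For every $n$, each box has a finite extension at which some $G_{n,m}$ is full.} Otherwise, starting from that box, we could take successive finite extensions with strictly increasing first coordinates, the $m$th of which is disjoint from $G_{n,m}$. Their common point would belong to $\I\setminus\bigcup_mG_{n,m}$, which is impossible.

(ii) \emph{If $G$ is full at $(i,S)$ and $j\geq i$, then $G$ is full at $(j,S\cup T)$ for comeager many $T\subseteq D_j\setminus D_i$.} Indeed, fix $l\geq j$ and a finite $E\subseteq D_l\setminus D_j$. The set
$$\{(T,R)\in\cP(D_j\setminus D_i)\times\cP(A\setminus D_l):\ S\cup T\cup E\cup R\in G\}$$
is $G_\delta$, and it is dense since its sections at finite sets $T$ are dense. By the Kuratowski--Ulam theorem, its section at $T$ is dense for comeager many $T$. As there are countably many pairs $(l,E)$, (ii) follows.

We now build three decreasing sequences of boxes, starting from $(0,\emptyset)$. At each stage the current boxes are $(i,S_0)$, $(i,S_1)$, $(i,S_2)$, with a common $i$. Each $r<3$ has finitely many sets $G_{n,m}$ assigned to it, all of them full at $(i,S_r)$. There are two kinds of tasks for $r$:
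\begin{itemize}
\item given $n$, make some $G_{n,m}$ full at the $r$th box and assign it to $r$;
\item given a set $G=\bigcap_pO_p$ already assigned to $r$ (with fixed open sets $O_p$) and given $p$, make the $r$th box a subset of $O_p$.
\end{itemize}
Each task can be fulfilled by replacing the $r$th box with a finite extension $(j,S_r\cup E)$, $j>i$. This follows from (i) in the first case and from fullness of $G$ in the second. At the same time we replace the other two boxes with
$$(j,S_{r'}\cup T)\quad\text{and}\quad(j,S_{r''}\cup((D_j\setminus D_i)\setminus T)).$$
Since complementation is a homeomorphism, (ii) lets us choose $T\subseteq D_j\setminus D_i$ so that all assigned sets remain full.

Arrange that every task is eventually treated, and let $Z_r$ be the common point of the $r$th sequence. Then each $Z_r$ belongs to $\bigcap_n\bigcup_mG_{n,m}=\I$, and $A=Z_0\cup Z_1\cup Z_2$. This contradicts $A\notin\I$.
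\end{proof}

As $\fin\otimes\fin$ is itself $\bS^0_4$, the dual class needs a different argument. We use Mathias conditions for the intersection of two ultrafilters.

\begin{lemma}\label{sigma4}
If $\I$ is a non-extendable $\bS^0_4$ ideal, then $\conv\leq_K\I$.
\end{lemma}

\begin{proof}
Write $\I=\bigcup_k\bigcap_n\bigcup_mK_{k,n,m}$, where each $K_{k,n,m}$ is closed. For $t\in2^{<\omega}$ and $X\subseteq\omega$, let $[t,X]$ be the family of all $Z\subseteq\omega$ such that the characteristic function of $Z$ extends $t$ and $Z\setminus|t|\subseteq X$. Let $\cH$ be the countable collection of all families of the form
$$\{X\subseteq\omega:\ [t,X]\subseteq K_{k,n,m}\}.$$
By closing off in $\omega$ steps, find a countable algebra $\cA\subseteq\cP(\omega)$ containing all finite sets and having the following property. Whenever $Y\in\cA$, $H_0,\ldots,H_r\in\cH$ (repetitions allowed) and $Y\subseteq Z_0\cup\ldots\cup Z_r$ for some $Z_i\in H_i$, such sets $Z_i$ can be found in $\cA$.

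By Proposition \ref{known}(a), it suffices to show that every $B\notin\I$ is split by a member of $\cA$. Suppose that some $B\notin\I$ is not, and put $\cB=\{Y\in\cA:\ B\subseteq^*Y\}$. This family contains all cofinite sets and is closed under finite intersections.

\smallskip
\noindent\emph{Step 1: two ultrafilters.}
No $Y\in\cB$ is covered by finitely many sets $Z_i\in H_i$, where $H_i\in\cH$ and $H_i\cap\cB=\emptyset$. Indeed, we could take $Z_i\in\cA$, and then one of these sets would have infinite intersection with $B$ and hence belong to $\cB$. Therefore there is a free ultrafilter $\U\supseteq\cB$ such that
\begin{equation}\label{reflect}
H\cap\U\neq\emptyset\ \implies\ H\cap\cB\neq\emptyset\qquad\text{for all }H\in\cH.
\end{equation}
Let $\V$ be an ultrafilter with $B\in\V$ and $\V\cap\I=\emptyset$. It is free and contains $\cB$.

Apply Lemma \ref{ultra} to get $(X_j)$ in $\U$ and $(X'_j)$ in $\V$, and put $W_j=X_j\cup X'_j\in\U\cap\V$. Every pseudo-intersection $D$ of $(W_j)$ belongs to $\I$. To see this, let $h(d)=\max\{j\leq d:\ d\in W_j\}$ for $d\in D$. The function $h$ is finite-to-one. Hence $\{d\in D:\ d\in X_{h(d)}\}$ is a pseudo-intersection of $(X_j)$, and the rest of $D$ is a pseudo-intersection of $(X'_j)$.

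\smallskip
\noindent\emph{Step 2: fixing $k$.}
A \emph{condition} is a pair $p=(t,X)$ with $t\in2^{<\omega}$ and $X\in\U\cap\V$. We write $[p]=[t,X]$, and $(t',X')\leq(t,X)$ if $t'$ extends $t$ and $[t',X']\subseteq[t,X]$. If $K$ is closed and $[p]\not\subseteq K$, then lengthening $t$ gives $q\leq p$ with $[q]\cap K=\emptyset$. Say that $p$ \emph{avoids} $(k,n)$ if there are no $q\leq p$ and $m$ with $[q]\subseteq K_{k,n,m}$. This property passes to smaller conditions.

We claim that there are $k$ and a condition $(t_0,A)$ such that
\begin{equation}\label{dense}
\text{no }q\leq(t_0,A)\text{ avoids }(k,n)\text{ for any }n.
\end{equation}
Otherwise we can recursively choose numbers $n_j$ and a decreasing sequence of conditions $(u_j,C_j)$ such that:
\begin{itemize}
\item $(u_j,C_j)$ avoids $(j,n_j)$;
\item $[u_j,C_j]\cap K_{k,n_k,m}=\emptyset$ for all $k,m\leq j$;
\item $|u_j|\geq j$ and $C_j\subseteq W_j$.
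\end{itemize}
The common point of the compact sets $[u_j,C_j]$ is outside $\I$ by the second item. By the third item it is a pseudo-intersection of $(W_j)$, contrary to Step 1.

\smallskip
\noindent\emph{Step 3: the game.}
Fix $k$ and $(t_0,A)$ as in \eqref{dense}. We describe a strategy for Player I in $G(\I,A\cap B)$. Before round $n$ he holds a condition $p_n=(t_n,A\cap Y_n)\leq(t_0,A)$ with $Y_n\in\cB$, starting with $Y_0=\omega$. By \eqref{dense}, there are $(t,X)\leq p_n$ and $m_n$ with $[t,X]\subseteq K_{k,n,m_n}$. Since $X\in\U$, \eqref{reflect} gives $Y\in\cB$ with $[t,Y]\subseteq K_{k,n,m_n}$.

Player I puts $Y_{n+1}=Y_n\cap Y$ and plays $l_n\geq|t|$ such that $B\setminus l_n\subseteq Y_{n+1}$. The answer $E_n$ is a finite subset of $(A\cap Y_{n+1})\setminus|t|$. Let $t_{n+1}$ be a proper extension of $t$ whose new ones are exactly at the elements of $E_n$. Then $p_{n+1}=(t_{n+1},A\cap Y_{n+1})$ satisfies
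$$p_{n+1}\leq p_n\quad\text{and}\quad[p_{n+1}]\subseteq[t,Y]\subseteq K_{k,n,m_n}.$$

The common point of the sets $[p_n]$ contains $\bigcup_nE_n$ and lies in $\bigcap_nK_{k,n,m_n}\subseteq\I$. So the strategy is winning, and $A\cap B\in\I$ by Lemma \ref{game}. This is impossible, because $A\cap B\in\V$.
\end{proof}

For the upper bound we use the ideal introduced in \cite{Kwela}. Put $\alpha_j=2^{-j-1}$ and let $\I_d$ be the ideal of subsets of $\omega$ of asymptotic density zero.

\begin{definition}[\cite{Kwela}]
A sequence $(x_i)$ in $[0,1]$ is \emph{quick} if it converges to some $x$ and
$$\{j\in\omega:\ \alpha_{j+1}\leq|x_i-x|<\alpha_j\text{ for some }i\}\in\I_d.$$
By $\K$ we denote the ideal of those subsets of $\mathbb{Q}\cap[0,1]$ which are covered by finitely many quick sequences.
\end{definition}

In \cite{Kwela} this ideal is denoted by $\conv(\I_d,(\frac{1}{2^{n+1}}))$. By \cite[Theorem 3.4 and its proof]{Kwela}, $\K$ is not extendable and $\conv\not\leq_K\K$. We improve the estimate $\bS^0_6$ of its complexity given there.

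\begin{lemma}\label{upper}
The ideal $\K$ is the intersection of a $\bS^0_4$ set and a $\bP^0_4$ set.
\end{lemma}

\begin{proof}
Throughout, $A$ ranges over subsets of $\mathbb{Q}\cap[0,1]$, and intervals are subintervals of $\mathbb{R}$ with rational endpoints. A set $A$ has at most $k$ accumulation points if and only if for every $p$ there are $k$ intervals of length less than $2^{-p}$ covering all but finitely many points of $A$. This is a $\bP^0_3$ condition. Hence $\conv$ is $\bS^0_4$, and the family $\cC$ of sets with exactly one accumulation point (i.e., infinite sets with at most one) is $\bP^0_3$.

For $x\in\mathbb{R}$ define
$$N(A,x)=\{j\in\omega:\ \alpha_{j+2}<|a-x|<\alpha_j\text{ for some }a\in A\}.$$
If $M$ is defined in the same way from the inequalities $\alpha_{j+1}\leq|a-x|<\alpha_j$, then $M\subseteq N(A,x)\subseteq M\cup\{j:\ j+1\in M\}$. Thus $M\in\I_d$ if and only if $N(A,x)\in\I_d$. Suppose that $A\in\cC$ has the accumulation point $x$. Then an injective enumeration of $A$ converges to $x$, and a sequence with another limit contains only finitely many points of $A$. Consequently,
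\begin{equation}\label{one}
A\in\K\iff N(A,x)\in\I_d.
\end{equation}

For finite $G\subseteq\omega$, let $\cR_G$ be the family of all $A$ for which there are a finite $E\subseteq A$ and a closed interval $L$ such that $A\subseteq^*L$ and $G\subseteq N(E,y)$ for all $y\in L$. The last requirement concerns only the pair $(E,L)$, and there are countably many such pairs. So $\cR_G$ is $\bS^0_2$. For $A\in\cC$ with the accumulation point $x$ we have
\begin{equation}\label{two}
A\in\cR_G\iff G\subseteq N(A,x).
\end{equation}
Indeed, $A\subseteq^*L$ implies $x\in L$, which gives one implication. For the other, choose a finite $E\subseteq A$ with $G\subseteq N(E,x)$. Since the inequalities defining $N$ are strict, any sufficiently short closed interval with $x$ in its interior can serve as $L$.

The family
$$\cQ=\left\{A:\ \forall_{p\in\omega}\ \exists_{n\in\omega}\ \forall_{l>n}\ \forall_{G\subseteq l}\ \left(|G|>2^{-p}l\implies A\notin\cR_G\right)\right\}$$
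is $\bP^0_4$, and $\cQ\cap\cC=\K\cap\cC$ by \eqref{one} and \eqref{two}. We claim that
$$\K=\conv\cap\bigcap_U\{A:\ A\cap U\notin\cC\ \text{ or }\ A\cap U\in\cQ\},$$
where $U$ ranges over open intervals. The inclusion $\subseteq$ is clear. If $A$ belongs to the right-hand side, surround each of its finitely many accumulation points by an open interval, so that the closures of these intervals are pairwise disjoint. The part of $A$ in each of them is in $\cC$, hence in $\cQ\cap\cC\subseteq\K$, and the rest of $A$ is finite. Thus $A\in\K$.

Each set in the countable intersection over $U$ is the union of a $\bS^0_3$ set and a $\bP^0_4$ set. Hence that intersection is $\bP^0_4$.
\end{proof}

The lower and upper bounds match.

\begin{theorem}\label{optimal}
\
\begin{itemize}
\item[(a)] If an ideal $\I$ is $\bS^0_4$ or $\bP^0_4$, then it is extendable to an $F_\sigma$ ideal if and only if $\conv\not\leq_K\I$.
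\item[(b)] There is a non-extendable ideal, namely $\K$, which is not Kat\v{e}tov above $\conv$ and is the intersection of a $\bS^0_4$ set and a $\bP^0_4$ set.
\item[(c)] Let $\I$ be any non-extendable Borel ideal with $\conv\not\leq_K\I$. Then every intersection of a $\bS^0_4$ subset and a $\bP^0_4$ subset of the Cantor space is a continuous preimage of $\I$. In particular, $\K$ is a continuous preimage of $\I$.
\end{itemize}
\end{theorem}

\begin{proof}
(a): One implication is Proposition \ref{known}(c). The other follows from Lemma \ref{sigma4} for $\bS^0_4$ ideals, and from Lemmas \ref{key} and \ref{pi4} for $\bP^0_4$ ideals.

(b): Combine Lemma \ref{upper} with the properties of $\K$ quoted from \cite{Kwela}.

(c): Let $S\subseteq2^\omega$ be $\bS^0_4$ and $P\subseteq2^\omega$ be $\bP^0_4$. Wadge's lemma (\cite[Theorem 21.14]{Kechris}) says that for Borel $C,D\subseteq2^\omega$, either $C$ is a continuous preimage of $D$, or $D$ is a continuous preimage of $2^\omega\setminus C$. By (a), $\I$ is neither $\bP^0_4$ nor $\bS^0_4$. Hence there are continuous $f,g:2^\omega\to\cP(\omega)$ with $S=f^{-1}[\I]$ and $P=g^{-1}[\I]$. Since $\I$ is an ideal, $S\cap P$ is the preimage of $\I$ under the continuous map $z\mapsto f(z)\cup g(z)$.
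\end{proof}

\section{Ramsey ideals}

We show that for a tall ideal both sides of the local dichotomy contradict the Ramsey property. One side is known (cf. \cite{HMTU}) and uses Sierpi\'nski's coloring.

\begin{lemma}\label{sierpinski}
If $\conv\leq_K\I|A$ for some $A\notin\I$, then $\I$ is not Ramsey.
\end{lemma}

\begin{proof}
Let $f$ witness $\conv\leq_K\I|A$. Color a pair $n<m$ from $A$ according to whether $f(n)\leq f(m)$. On a homogeneous set $H$ the function $f$ is monotone, so $f[H]\in\conv$ and $H\in\I$.
\end{proof}

For the other side, let $\U$ be a free ultrafilter. A \emph{$\U$-tree} is a family $T$ of finite subsets of $\omega$ which contains $\emptyset$, is closed under initial segments, and satisfies $\{m:\ t\cup\{m\}\in T\}\in\U$ for all $t\in T$. By $[T]$ we denote the family of infinite sets all of whose finite initial segments are in $T$. A theorem of A. Louveau (\cite{Louveau}; see also \cite[Chapter 7]{Todorcevic}) states that for every analytic $\mathcal{X}\subseteq[\omega]^\omega$ there is a $\U$-tree $T$ with $[T]\subseteq\mathcal{X}$ or $[T]\cap\mathcal{X}=\emptyset$. By symmetry, the same holds for coanalytic $\mathcal{X}$.

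\begin{lemma}\label{extramsey}
If $\I$ is a tall extendable ideal which is analytic or coanalytic, then $\I$ is not Ramsey.
\end{lemma}

\begin{proof}
Let $\J\supseteq\I$ be an $F_\sigma$ ideal and let $\U$ be an ultrafilter disjoint from $\J$. Take a $\U$-tree $T$ such that $[T]\subseteq\I$ or $[T]\cap\I=\emptyset$. The sets
$$X_n=\{m>n:\ t\cup\{m\}\in T\text{ for all }t\in T\text{ with }t\subseteq n+1\}$$
form a decreasing sequence in $\U$. Call an infinite $H\subseteq X_0$ \emph{diagonal} if $m\in X_n$ for all $n<m$ in $H$. Diagonal sets exist (choose $h_0\in X_0$ and $h_{i+1}\in X_{h_i}$), and by induction on initial segments they belong to $[T]$. Infinite subsets of a diagonal set are diagonal, so by tallness some diagonal set is in $\I$. Therefore $[T]\subseteq\I$.

By Proposition \ref{known}(b), $(X_n)$ has a pseudo-intersection $A\subseteq X_0$ with $A\notin\J$, so $A\notin\I$. For $n<m$ in $A$, put $c(\{n,m\})=1$ if $m\in X_n$, and $c(\{n,m\})=0$ otherwise. A homogeneous set of color $0$ is finite, because each $A\setminus X_n$ is finite. An infinite homogeneous set of color $1$ is diagonal. Thus all homogeneous sets belong to $\I$.
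\end{proof}

\begin{theorem}\label{ramsey}
There is no tall analytic Ramsey ideal. Moreover, an analytic ideal is Ramsey if and only if none of its restrictions is tall.
\end{theorem}

\begin{proof}
Let $\I$ be tall and analytic. If it is extendable, apply Lemma \ref{extramsey}. If not, apply Theorem \ref{local} and Lemma \ref{sierpinski}. In both cases $\I$ is not Ramsey.

Restrictions of an analytic Ramsey ideal are analytic and Ramsey, so they are not tall. Conversely, if no restriction of $\I$ is tall, then each $A\notin\I$ contains an infinite set $B$ with no infinite subset in $\I$. It remains to apply Ramsey's theorem on $B$.
\end{proof}

\section{Concluding remarks}

Alternative (c) cannot be removed from Theorem \ref{local}, as the ideal $\K$ shows. In fact, the theorem says that every analytic counterexample to Question \ref{qH} has a restriction Kat\v{e}tov above $\fin\otimes\fin$. No P-ideal has such a restriction, so we also recover the positive answer for analytic P-ideals.

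Theorem \ref{local} does not extend to coanalytic ideals. Indeed, consider the tall coanalytic Ramsey ideal constructed in \cite{HMTU}. It is not extendable by Lemma \ref{extramsey}, and none of its restrictions is Kat\v{e}tov above $\conv$ by Lemma \ref{sierpinski}.

Finally, it was suggested in \cite[Section 4]{Kwela} that $\conv$ might still characterize extendability, through a condition more involved than $\conv\not\leq_K\I$. Corollary \ref{char} provides one: an ideal is extendable to an $F_\sigma$ ideal if and only if it is contained in an analytic ideal none of whose restrictions is Kat\v{e}tov above $\conv$.

\end{document}
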